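# Regular vacuum black lenses: every five-dimensional rod structure can be balanced by black rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every admissible rod structure for five-dimensional stationary, biaxisymmetric vacuum gravity becomes that of a regular, asymptotically flat solution once finitely many black rings are added. In particular, every lens space $L(p,q)$ occurs as a non-degenerate horizon component of an asymptotically flat vacuum spacetime with no singularity, conical or otherwise, on or outside the horizons. The proof has two steps. Two rapidly spinning rings turn every strut into a conical deficit, and a chain of small rings then replaces each deficit exactly.

## 1. Introduction

The vacuum Einstein equations in $D$ dimensions with $D-2$ commuting Killing fields are integrable. Aniceto, Câmara, Cardoso and Rosselló [1] proved that a canonical Wiener–Hopf factorization of a monodromy matrix always yields a solution. Like inverse scattering, this gives many local solutions, but it does not say which regular black holes exist. In four dimensions, Han, Khuri, Weinstein and Xiong [2] have shown that every asymptotically flat vacuum configuration with more than one horizon has a conical singularity.

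In five dimensions the best previous results are the following.

* Hollands and Yazadjiev [3] showed that each horizon component is $S^3$, $S^1\times S^2$ or a lens space, and that a solution is determined by its rod structure and angular momenta.
* Khuri, Weinstein and Yamada [4] (see also [5]) solved the reduced equations for all these topologies. They left open smoothness at the axes and the absence of conical singularities, and called finding regular vacuum black holes with lens topology an important open problem.
* The known regular asymptotically flat solutions have only spherical and ring horizons. They include the Myers–Perry black hole, black rings [6], and black Saturns, di-rings and bi-rings [7].
* The explicit vacuum black lenses of [8] are singular. Lucietti and Tomlinson [9] excluded the simplest lens rod structure, rigorously in two singly spinning cases and numerically in general. Regular black lenses do exist in supergravity [10].
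* Sakamoto and Tomizawa [11] construct monodromy matrices from rod data. They record that the existence of a regular vacuum black lens is still open in December 2026.

We show that no further topological restriction exists if auxiliary black rings are allowed.

### Definitions

*Rod data* $\mathcal D$ consist of *junctions* $z_1<\dots<z_n$, with $n\ge1$, and labelled *rods* $I_k=(z_k,z_{k+1})$ for $0\le k\le n$, where $z_0=-\infty$ and $z_{n+1}=\infty$. Each rod is a *horizon rod* or an *axis rod*. An axis rod carries a primitive vector $v_k\in\mathbb Z^2$, defined up to sign, and a twist constant $c_k\in(\mathbb R^2)^*$. We impose the usual admissibility conditions:

* $I_0$ and $I_n$ are axis rods, with $v_0=e_1$ and $v_n=e_2$;
* no two horizon rods are adjacent;
* adjacent axis rods have the same $c$, and their vectors form a basis of $\mathbb Z^2$.

A junction of two axis rods is a *corner*. Any other junction is a *pole*.

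The angular momenta of a horizon are a fixed multiple of the jump of $c$ across it. Suppose its neighbouring vectors are $v$ and $qv+pw$, where $(v,w)$ is a basis of $\mathbb Z^2$. Then its topology is $L(p,q)$, with $L(0,1)=S^1\times S^2$ and $L(1,0)=S^3$. To *insert a ring* is to turn a compact subinterval of an axis rod into a horizon rod, keeping the vector $v$ on both sides.

A *regular solution* is a real-analytic, globally hyperbolic, Ricci-flat exterior with $\mathbb R\times T^2$ symmetry that has three further properties.

* It has no conical or orbifold singularities.
* It extends analytically through a non-degenerate bifurcate Killing horizon at each horizon rod.
* It equals the Minkowski metric on $\mathbb R^{1,4}$ up to $O(R^{-2})$ at spatial infinity, with the corresponding decay of all derivatives.

### Results

**Theorem 1.** *Let $\mathcal D$ be any rod data. One can insert finitely many rings so that the result is the rod data of a regular solution. The horizons of $\mathcal D$ keep their topologies, rod lengths and angular momenta. All but two of the inserted rings have zero angular momenta.*

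**Corollary 2.**

*(a) Any finite list of manifolds $S^3$, $S^1\times S^2$ and $L(p,q)$ occurs among the horizon components of a regular solution whose remaining horizon components are rings.*

*(b) Let $X$ be any connected sum of copies of $S^2\times S^2$, $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$. Some regular solution has as Cauchy surface the complement in $X$ of a point and finitely many copies of $S^1\times B^3$.*

Sections 2 and 3 attach to any rod data a spacetime that is regular except possibly for a cone angle $2\pi e^{-b}$ along each bounded axis rod. If $b>0$ the rod has a deficit, and if $b<0$ it is a strut. Theorem 1 follows from the next two results.

**Theorem 3.** *Suppose that $b>0$ on every bounded axis rod of $\mathcal D$, and let $\varepsilon>0$. For every sufficiently large $N$ one can insert $N$ rings with zero angular momenta in each bounded axis rod, with total rod length less than $\varepsilon$, so that the resulting solution is regular. As $\varepsilon\to0$, these metrics converge smoothly to the original one on compact sets away from the rods.*

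**Theorem 4.** *For any $\mathcal D$, one can insert one spinning ring in each of the two unbounded rods so that $b>0$ on every bounded axis rod of the new data.*

Our solutions have many horizon components and are not given in closed form. We do not decide whether a vacuum black lens can exist with a *connected* horizon, and we make no claim about stability.

The main tool is Proposition 9. It shows that the cone angles of the nonlinear problem agree with those of a diagonal Weyl metric, up to an error that does not depend on the number of inserted horizons.

We use Weinstein's harmonic map framework [12] and the Bach–Weyl force calculation [13]. The chains are suggested by the periodic solutions of Myers and Korotkin–Nicolai [14]. Li and Sun [15] removed cone angles by a topological argument in the setting of gravitational instantons.

## 2. The harmonic map of a rod data set

### 2.1 Reduction

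Let $(\rho,z)$ be cylindrical coordinates on $\mathbb R^3$. Put $\Gamma=\{\rho=0\}$, $r_s=\sqrt{\rho^2+(z-s)^2}$ and $r=r_0$. All maps are rotation invariant.

Let $\mathcal P$ be the space of positive quadratic forms of determinant one on $\operatorname{span}(e_1,e_2,e_3)$, with metric $\operatorname{tr}(\Phi^{-1}d\Phi)^2$ and distance $d$. It is complete, simply connected and non-positively curved. We write $|X|$ for the $\Phi$-length of a vector $X$.

A map $\Phi:\mathbb R^3\setminus\Gamma\to\mathcal P$ is harmonic if $\operatorname{div}(\Phi^{-1}\nabla\Phi)=0$. Write
$$|w+se_3|^2=h(w,w)+f^{-1}(s-\omega(w))^2,\qquad w\in\mathbb R^2,\quad f=\det h .$$
Let $\partial=\partial_\rho-i\partial_z$, and let $\star$ be the Hodge star of the half-plane. By Maison's reduction [16, 3, 4], if $\Phi$ is harmonic then the equations
$$da^i=\rho f^{-1}h^{ij}\star d\omega_j,\qquad \partial\lambda=\tfrac{\rho}{8}\operatorname{tr}(\Phi^{-1}\partial\Phi)^2 \tag{1}$$
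are integrable, and the metric
$$g=f^{-1}e^{2\lambda}(d\rho^2+dz^2)-f^{-1}\rho^2dt^2+h_{ij}(d\phi^i+a^idt)(d\phi^j+a^jdt) \tag{2}$$
is Ricci-flat on $\{\rho>0\}$. The angles $\phi^i$ have period $2\pi$.

Call a basis $(E_1,E_2,E_3)$ *unimodular* if its determinant is $\pm1$. In the coordinates $X^a$ of such a basis, write
$$\Phi=e^{2u_1}(X^1)^2+e^{2u_2}(X^2+\tau X^1)^2+e^{2u_3}(X^3-\omega_1X^1-\omega_2X^2)^2,\qquad \textstyle\sum u_a=0 .$$
Put
$$\theta_{12}=e^{u_2-u_1}d\tau,\qquad \theta_{23}=e^{u_3-u_2}d\omega_2,\qquad \theta_{13}=e^{u_3-u_1}(d\omega_1-\tau\,d\omega_2).$$
Then
$$\tfrac18\operatorname{tr}(\Phi^{-1}d\Phi)^2=\tfrac12\sum du_a^2+\tfrac14\sum\theta_{ab}^2, \tag{3}$$
and the harmonic map equations include
$$\Delta u_3=\tfrac12(|\theta_{13}|^2+|\theta_{23}|^2),\qquad -\Delta u_1=\tfrac12(|\theta_{12}|^2+|\theta_{13}|^2). \tag{4}$$

We write $[X_1,X_2,X_3;\,l_1,l_2,l_3]$ for the form in which the vectors $X_a$ are orthogonal and have lengths $l_a$. If the $X_a$ are constant and the $\log l_a$ are harmonic, this is a harmonic map, which we call a *Weyl map*.

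We use the following standard facts.

* The Dirichlet problem for harmonic maps into $\mathcal P$ on a smooth bounded domain has a unique smooth solution [17].
* The distance between two harmonic maps into $\mathcal P$ is subharmonic.
* If a harmonic map sends a ball of radius $R$ into a set of diameter $K$, its gradient at the centre is at most $C(K)/R$ [18]. Higher derivative bounds follow.
* A bounded subharmonic function extends subharmonically across $\Gamma$.

### 2.2 Local models

An axis rod with data $(v,c)$ determines a *flag*. Its line is spanned by $P=v+c(v)e_3$, and its plane is $L=\{w+c(w)e_3: w\in\mathbb R^2\}$. A basis is *adapted* to the flag if, after reordering, its first vector spans the line and its first two vectors span the plane. We will often use the following remark.

> **(F)** Suppose two forms in $\mathcal P$ are diagonal in bases adapted to the same flag, with bounded transition matrices. Suppose both have lengths comparable to $(e^S,1,e^{-S})$, with $S$ bounded above. Then their distance is bounded.

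Indeed, the transition matrices are triangular, so each form is at most a bounded multiple of the other.

A *junction basis* at $z_k$ is a unimodular basis such that, for each adjacent axis rod, $L=\operatorname{span}(E_1,E_2)$ and $P$ is proportional to $E_1$ or $E_2$. That rod then has *exponent* $m=(1,0,-1)$ or $m=(0,1,-1)$, respectively. A horizon rod has exponent $0$.

Unless stated otherwise we use a *standard* junction basis. This means $E_3=e_3$ and $E_i=w_i+c(w_i)e_3$, where $(w_1,w_2)$ is a basis of $\mathbb Z^2$ containing the adjacent rod vectors.

Let $J_k=(z_{k-1},z_{k+1})$. For $s\in J_k$ let $m(s)$ be the exponent at $s$, equal to $m^-$ below $z_k$ and $m^+$ above it. Define conformal coordinates $x,y\ge0$ by
$$x^2=r_{z_k}+(z-z_k),\qquad y^2=r_{z_k}-(z-z_k).$$
Then $\rho=xy$ and $d\rho^2+dz^2=(x^2+y^2)(dx^2+dy^2)$.

Let $Z$ be any measurable subset of the union of the bounded axis rods. It will be the set of inserted horizons. In the junction basis define the Weyl map
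$$\Phi_k^Z=\operatorname{diag}(e^{2U_a}),\qquad U=m^-\log x+m^+\log y+\frac12\int_{Z\cap J_k}\frac{m(s)}{r_s}\,ds, \tag{5}$$
and put $\Phi_k=\Phi_k^\emptyset$.

At infinity we use coordinates $x,y$ centred at $z=0$. With $c_-=c_0$ and $c_+=c_n$, the two Minkowski models are
$$\Phi_\pm=[\,e_1+c_\pm(e_1)e_3,\ e_2+c_\pm(e_2)e_3,\ e_3;\ x,\ y,\ 1/(xy)\,].$$

### 2.3 Existence with uniform bounds

**Lemma 5 (patching).** *Let $\{\Omega_\alpha\}$ be a locally finite family of bounded, rotation invariant open sets in $\mathbb R^3$. Let $\chi_\alpha\in C_c^\infty(\Omega_\alpha;[0,1])$ be such that the sets $\{\chi_\alpha=1\}$ cover $\mathbb R^3$. Let $\Psi_\alpha$ be harmonic on $\Omega_\alpha\setminus\Gamma$, with $d(\Psi_\alpha,\Psi_\beta)\le\varepsilon_\alpha$ on every overlap. Suppose that $0<\varepsilon_\alpha\to0$ and that*
$$W(p)=\sum_\alpha\varepsilon_\alpha\int\frac{|\Delta\chi_\alpha(q)|}{|p-q|}\,dq$$
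*is bounded. Then there is a harmonic map $\Phi$ on $\mathbb R^3\setminus\Gamma$ with $d(\Phi,\Psi_\alpha)\le W+2\varepsilon_\alpha$ on each $\Omega_\alpha\setminus\Gamma$.*

*Proof.* Average the forms $\Psi_\alpha$ with a partition of unity and normalize the determinant. This gives a smooth map $\Psi$ with $d(\Psi,\Psi_\alpha)\le C\varepsilon_\alpha$. Solve the Dirichlet problem with boundary values $\Psi$ on $\{r<R,\ \rho>e^{-R}\}$, with the edges rounded inside $\{\rho\le 2e^{-R}\}$. For the solution $\Phi$ put
$$\Lambda(p)=\max_{\alpha:\,p\in\Omega_\alpha}\big(d(\Phi,\Psi_\alpha)-2\varepsilon_\alpha(1-\chi_\alpha)\big)(p).$$

An index $\alpha$ with $\chi_\alpha(p)=0$ cannot attain the maximum, as one sees by comparing with an index $\beta$ for which $\chi_\beta(p)=1$. So $\Lambda-W$ is locally a maximum of finitely many subharmonic functions, and is subharmonic.

On the boundary $\Lambda\le C$, and on the part $r=R$ we have $\Lambda\le o(1)$ as $R\to\infty$. Since $\log\rho$ is harmonic,
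$$\Lambda\le W+o(1)+C\,\frac{\log(R/\rho)}{\log(Re^R/2)} .$$
By the interior estimates, a subsequence converges as $R\to\infty$. The limit satisfies $\Lambda\le W$. ∎

If $\Delta\chi_\alpha$ is $O(R^{-2})$ and supported in $\{r\le CR\}$, that patch contributes at most
$$C\varepsilon_\alpha\min(1,R/r) \tag{6}$$
to $W$. This applies to the *half shells* $\{R<r<4R,\ \pm z>-r/2\}$, where $R$ is a power of $2$.

**Proposition 6.** *For each $\mathcal D$ and $Z$ there is a unique harmonic map $\Phi^Z$ on $\mathbb R^3\setminus\Gamma$ such that*

1. *$d(\Phi^Z,\Phi_k^Z)\le C$ on $\{0<\rho\le1,\ z\in J\}$, for each $k$ and each compact $J\subset J_k$;*
2. *$d(\Phi^Z,\Phi_\pm)\le C/r$ on $\{\pm z>-r/2\}$ for large $r$.*

*The constants may depend on $\mathcal D$ and $J$, but not on $Z$.*

*Proof.* We apply Lemma 5 with three kinds of patches.

* Cover the far region by half shells carrying $\Phi_\pm$.
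* Cover the rest of the axis by cylinders over intervals $J_k'\Subset J_k$, carrying $\Phi_k^Z$.
* Cover what remains by one patch, relatively compact in $\mathbb R^3\setminus\Gamma$, carrying a constant map.

Two cylinders overlap over a compact part of a single rod $I$. If $I$ is a horizon rod, both models are bounded there. If $I$ is an axis rod, both have $U=mS+O(1)$, where
$$S=\log\rho+\tfrac12\int_{Z\cap I}r_s^{-1}ds\le C .$$
So (F) bounds their distance uniformly in $Z$. The same argument handles the overlap of a cylinder and a half shell. On compact sets away from the axis all the models are uniformly bounded.

Where $|z|<r/2$ we have $|e_3|/|e_i|=O(r^{-3/2})$ for $i=1,2$. Hence $d(\Phi_+,\Phi_-)=O(r^{-3/2})$ there. By (6), $W\le C/(1+r)$, and Lemma 5 gives a map with properties 1 and 2.

The distance between two such maps is bounded, subharmonic and tends to zero at infinity. It therefore vanishes. ∎

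Suppose $Z$ is a finite union of disjoint compact intervals inside the bounded axis rods. Let $\mathcal D^Z$ be the data obtained by inserting these intervals as rings, without changing any twist constant. By (F) and uniqueness, $\Phi^Z$ is also the map that Proposition 6 attaches to $(\mathcal D^Z,\emptyset)$.

## 3. Regularity

Smoothness of the metric coefficients at the axis is a hypothesis in [4]. We prove it for our maps using the relation with the anti-self-dual Yang–Mills equations [19].

Call a function *even* if it is real-analytic in $(x^2,y^2)$ up to the boundary of the quadrant $x,y\ge0$. The symbol $\ast$ stands for an unspecified even function.

**Lemma 7.** *Let $\Omega\subset\mathbb R^3$ be open and rotation invariant. Let $\Phi$ be harmonic on $\Omega\setminus\Gamma$ with $d(\Phi,\Phi_k)\le K$. Then, in the junction basis,*
$$\Phi_{ab}=x^{2\max(m_a^-,m_b^-)}\,y^{2\max(m_a^+,m_b^+)}F_{ab}$$
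*with $F_{ab}$ even. On compact subsets of $\Omega$, each $C^l$ norm of $F_{ab}-\delta_{ab}$ is bounded in terms of $K$, and is $O(K)$ for $K\le1$.*

*Proof.* Regard $\Phi$ as a function of $(\zeta_1,\zeta_2)\in\mathbb C^2$ through $x=|\zeta_1|$ and $y=|\zeta_2|$. Since $\rho=xy$, the harmonic map equation becomes
$$\sum_j\partial_{\bar\zeta_j}(\Phi^{-1}\partial_{\zeta_j}\Phi)=0 .$$
The Hermitian matrix $H=B^\dagger\Phi B$ satisfies the same equation whenever $B$ is holomorphic and invertible. Take $B=\operatorname{diag}(\zeta_1^{-m_a^-}\zeta_2^{-m_a^+})$. Then $e^{-K}\le H\le e^K$ off the set $\{\zeta_1\zeta_2=0\}$, and
$$\Delta H=4\sum_j(\partial_{\bar\zeta_j}H)H^{-1}\partial_{\zeta_j}H. \tag{7}$$

Taking the trace gives $\Delta\operatorname{tr}H\ge c|\nabla H|^2$. Hence $\int\chi^2|\nabla H|^2\le C\int|\nabla\chi|^2$ for test functions $\chi$ supported off $\{\zeta_1\zeta_2=0\}$. That set has zero capacity, so $H\in W^{1,2}_{\rm loc}$ and $H$ solves the equation weakly across it.

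By Bando–Siu [20, Proposition 1], a $W^{1,2}$ weak solution with $H$ and $H^{-1}$ bounded is $C^{1,\alpha}_{\rm loc}$, with interior estimates depending only on those bounds. Elliptic regularity for (7) then gives analyticity and bounds on all derivatives. Reading (7) as a linear system for $H-\mathrm{Id}$ gives the $O(K)$ estimate.

Finally, $H_{ab}$ has weights $m_a^--m_b^-$ and $m_a^+-m_b^+$ under rotation of $\zeta_1$ and $\zeta_2$. For positive real $\zeta_1,\zeta_2$ it is therefore $x^{|m_a^--m_b^-|}y^{|m_a^+-m_b^+|}$ times an even function. ∎

### 3.1 Near a junction

Work in a standard junction basis. This amounts to an integral change of the angles and a constant shift of $\omega$. By symmetry we may assume $m^-=(1,0,-1)$. Lemma 7 gives $u=m^-\log x+m^+\log y+\tilde u$ with $\tilde u$ even, and
$$\begin{array}{llll}
\text{at a pole:}&\tau=x^2\ast,&\omega_1=x^4\ast,&\omega_2=x^2\ast;\\
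\text{at a corner:}&\tau=x^2\ast,&\omega_1=x^4y^2\ast,&\omega_2=x^2y^4\ast.
\end{array}\tag{8}$$
Each $\theta_{ab}$ is therefore analytic in $(x,y)$ and has a definite parity under each reflection. So the tensor $\Theta=\frac12\sum d\tilde u_a^2+\frac14\sum\theta_{ab}^2$ is analytic and reflection invariant.

**The shift.** With $X=x^2$ and $Y=y^2$ we have $\rho\star dF=\pm(XF_X\,dY-YF_Y\,dX)$. Also
$$h^{11}=e^{-2u_1},\qquad h^{12}=-\tau e^{-2u_1},\qquad h^{22}=e^{-2u_2}+\tau^2e^{-2u_1}.$$
Substituting (8) in (1) gives $da^i=\ast\,dX+\ast\,dY$, so $a$ is even. At a pole the coefficient of $dX$ is divisible by $Y$. Hence $a$ equals a constant $a_H$ on the horizon $y=0$.

**The conformal factor.** Put $e^{2\gamma}=f^{-1}e^{2\lambda}(x^2+y^2)$ and $D=\partial_x-i\partial_y$. In these coordinates (1) reads $(D\rho)(D\lambda)=\frac\rho8\operatorname{tr}(\Phi^{-1}D\Phi)^2$. Using (3), this becomes
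$$(y-ix)D\gamma=y\,D\tilde u_1-ix\,D\tilde u_j+xy\,\Theta(D,D), \tag{9}$$
where $j=3$ at a pole and $j=2$ at a corner. So $\gamma$ is analytic up to the boundary, except possibly at the origin.

To treat the origin, let $\xi=y-ix$ and let $F$ be the right side of (9). Since $\bar D\xi=0$, the function $\bar\xi\,\bar DF=|\xi|^2\bar DD\gamma$ is real. Hence $\xi$ divides $\bar DF$ in the ring of convergent power series in $\xi,\bar\xi$. As $\bar D=2i\,\partial/\partial\bar\xi$ and $F(0)=0$, it follows that $\xi$ divides $F$. Thus $\gamma$ is analytic at the origin too. It is even, because (9) is reflection invariant.

By (9), $\gamma-\tilde u_1$ equals a constant $b$ on $x=0$, and the cone angle there is $2\pi e^{-b}$. In invariant terms,
$$b=\lim_{\rho\to0}\big(\lambda+\log\rho+\log|e_3|-\log|P|\big). \tag{10}$$
Likewise $\gamma-\tilde u_j$ is constant on $y=0$. At a corner this constant is the value of $b$ for the second rod. At a pole we call it $-\log\kappa$.

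**Extension of the metric.** Suppose that $b=0$ on the adjacent axis rods. At a corner, (2) and (8) give
$$g=e^{2\gamma}\big(dx^2+x^2(d\phi^1)^2+dy^2+y^2(d\phi^2)^2\big)+\mathcal Q(x^2d\phi^1,\ y^2d\phi^2,\ dt),$$
where $\mathcal Q$ denotes a quadratic form with even coefficients. At a pole, in terms of the co-rotating angles $\phi+a_Ht$, again denoted by $\phi$,
$$g=e^{2\gamma}\big(dx^2+x^2(d\phi^1)^2+dy^2-\kappa^2y^2dt^2\big)+\mathcal Q(x^2d\phi^1,\ y^2dt,\ d\phi^2).$$
The first expression is analytic in the coordinates $(xe^{i\phi^1},ye^{i\phi^2},t)$. The second is analytic in $(xe^{i\phi^1},y\cosh\kappa t,y\sinh\kappa t,\phi^2)$. In both cases the volume density is a constant multiple of $e^{2\gamma}$, so the metric is non-degenerate. These charts cover the whole interval $J_k$. Each horizon is bifurcate, with surface gravity $\kappa>0$.

### 3.2 Near infinity

The maps $\Phi_\pm$ are corner models. On a half shell where $x^2+y^2\asymp R^2$, divide $x,y,t,E_1,E_2$ by $R$ and multiply $E_3$ by $R^2$. This preserves the model and $\gamma$. It replaces $g$ by $R^{-2}g$ and $a$ by $Ra$.

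Lemma 7 now applies with $K=O(R^{-2})$. So $\tilde u$ and the even factors in (8) are $O(R^{-2})$ in every rescaled $C^l$ norm. By (1) and (9), the same holds for $R\,da$ and $d\gamma$.

It follows that $a$ and $\gamma$ have limits at infinity. **We fix the integration constants in (1) by making these limits zero.** Then $b=0$ on both unbounded rods. The corner formula shows that $g$ is Minkowskian up to $O(R^{-2})$, with the corresponding decay of derivatives.

These estimates are uniform in $Z$. In particular, $\lambda$ is bounded on compact subsets of $\mathbb R^3\setminus\Gamma$, uniformly in $Z$.

Along a causal curve, $e^{2\gamma}(dx^2+dy^2)\le f^{-1}\rho^2dt^2$. The factor $f^{-1}\rho^2$ is bounded, and it is $O(y^2)$ near a horizon $y=0$. A causal curve therefore cannot reach a horizon or infinity in finite $t$. Since the torus is compact, the level sets of $t$ are Cauchy surfaces when there are no conical singularities. We have proved:

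> **If $b=0$ on every bounded axis rod, then (2) is a regular solution.**

### 3.3 Continuity

Let $G$ be an open interval in an axis rod with $|G\cap Z|=0$. Near compact subsets of $G$, the map $\Phi^Z$ is at bounded distance from $\Phi_k$, uniformly in $Z$. So (10) defines a constant $b(Z,G)$ along $G$.

**Lemma 8.** *If $|Z_j\triangle Z|\to0$, then $\Phi^{Z_j}$ and its metric converge smoothly on compact subsets of $\{\rho>0\}$ to $\Phi^Z$ and its metric. If also $|G\cap Z_j|=0$ for all $j$, then $b(Z_j,G)\to b(Z,G)$.*

*Proof.* The models (5) converge locally uniformly off $\Gamma$. By the uniform bounds of Proposition 6, every subsequence of $\Phi^{Z_j}$ has a further subsequence converging to a map with properties 1 and 2 for $Z$. By uniqueness this limit is $\Phi^Z$.

The uniform estimates at infinity give convergence of $\lambda$ and $a$. Near $G$, Lemma 7 and (9) bound the derivatives of $\tilde u$ and $\gamma$ uniformly up to the axis. Their boundary values therefore converge. ∎

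## 4. A uniform estimate for the cone angles

**Proposition 9.** *Let $\Omega'\Subset\Omega$ be bounded solid cylinders about $\Gamma$. Let $\Phi$ be a harmonic map and $\Phi_0=\operatorname{diag}(e^{2U_a})$ a Weyl map on $\Omega\setminus\Gamma$, with*
$$d(\Phi,\Phi_0)\le K,\qquad \rho|\nabla U|\le K .$$
*Let $\lambda$ and $\lambda_0$ be the corresponding solutions of (1). Then the oscillation of $\lambda-\lambda_0$ on $\Omega'\setminus\Gamma$ is at most $C(K,\Omega,\Omega')$.*

*Proof.* Choose $\Omega'\Subset\Omega''\Subset\Omega$. Put $w=u-U$ and $\mathcal E=\sum|\theta_{ab}|^2$. The function $w$ is bounded, because $e^{u_3}=|E_3|$ and $e^{-u_1}=|E_2\wedge E_3|$.

For $p\in\Omega''\setminus\Gamma$ and a small fixed $c$, the map $\Phi$ has bounded oscillation on the ball of radius $c\rho(p)$ about $p$. The gradient estimate and (3) give $|\nabla u|^2+\mathcal E\le C\rho^{-2}$. By (1) and (3),
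$$|\nabla(\lambda-\lambda_0)|\le C(|\nabla w|+\rho\,\mathcal E). \tag{11}$$

By (4), the bounded functions $w_3$ and $-w_1$ are subharmonic off $\Gamma$, and hence on all of $\Omega$. Let $\mu$ be the sum of their distributional Laplacians. This is a positive measure with $\mu\ge\frac12\mathcal E\,dq$.

Take a cutoff $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on $\Omega''$. Testing $\mu$ against $\chi(q)$ and against $\chi(q)/|p-q|$ gives
$$\mu(\Omega'')\le C,\qquad \int_{\Omega''}\frac{d\mu(q)}{|p-q|}\le C\quad\text{for all }p\in\Omega'\setminus\Gamma. \tag{12}$$

Apply the Riesz decomposition to $w_3$ and $-w_1$ on $\Omega''$. Their harmonic parts are bounded in $L^1$, and so have bounded gradient on $\Omega'$. Since $w_2=-w_1-w_3$,
$$|\nabla w(q)|\le C+C\int_{\Omega''}\frac{d\mu(q')}{|q-q'|^2}\qquad\text{on }\Omega'\setminus\Gamma .$$
By scaling, $\int_{\mathbb R^3}|p-q|^{-2}|q-q'|^{-2}dq=C/|p-q'|$. Together with (12), this gives
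$$\int_{\Omega'}\frac{|\nabla w(q)|}{|p-q|^2}\,dq\le C .$$

The same bound holds with $\rho\mathcal E$ in place of $|\nabla w|$. Where $|p-q|\ge\rho(p)/2$ we have $\rho(q)\le3|p-q|$, and (12) applies. On the remaining ball we have $\rho\mathcal E\le C/\rho(p)$, and the integral is again bounded.

By (11), therefore,
$$\int_{\Omega'}\frac{|\nabla(\lambda-\lambda_0)(q)|}{|p-q|^2}\,dq\le C\qquad\text{for all }p\in\Omega'\setminus\Gamma .$$
On a convex domain, this integral controls the difference between $(\lambda-\lambda_0)(p)$ and the mean of $\lambda-\lambda_0$. This follows by integrating along segments from $p$, as in [21, Lemma 7.16]. Almost all these segments avoid $\Gamma$. ∎

Now let $I=(z_k,z_{k+1})$ be a bounded axis rod, and let $G\subset I$ be an open interval disjoint from $Z$. For $z\in G$ put
$$\Sigma=(Z\cap I)\cup[z_k-1,z_k]\cup[z_{k+1},z_{k+1}+1],\qquad Q(G)=\iint_{\substack{s,s'\in \Sigma\\ s<z<s'}}\frac{ds\,ds'}{(s'-s)^2}.$$

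**Proposition 10.** *There is a constant $C$, depending only on $\mathcal D$, such that*
$$-Q(G)-C\le b(Z,G)\le-\tfrac12Q(G)+C. \tag{13}$$

*Proof.* By symmetry, assume that $z$ lies in the lower half of $I$. We work at the junction $z_k$, so $I$ has exponent $m^+$. Fix $\delta_0\in(0,1)$ smaller than a quarter of every rod length of $\mathcal D$, and let $J=[z_k-\delta_0,z_{k+1}-\delta_0]$. Put
$$\sigma(s)=m(s)\mathbf 1_{s\notin Z}-m^+,\qquad V=-\frac12\int_J\frac{\sigma(s)}{r_s}\,ds,\qquad U=m^+\log\rho+V .$$

Choose a fixed cylinder that contains the closed lower half of $I$ and lies over a compact subinterval of the interior of $J$. There $U$ differs from (5) by a uniformly bounded function, and $\rho|\nabla U|\le C$. So Proposition 9 applies to $\Phi^Z$ and $\Phi_0=\operatorname{diag}(e^{2U_a})$.

Let $\alpha=\lambda_0+\log\rho-m^+\cdot U$. Since $|m^+|^2=2$, equation (1) gives $\partial\alpha=\frac\rho2\,\partial V\cdot\partial V$.

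Let $\vartheta$ be the angle subtended at $(\rho,z)$ by the axis points $s$ and $s'$. Direct differentiation gives
$$\partial\cos\vartheta=(s-s')^2\rho\,\partial(r_s^{-1})\,\partial(r_{s'}^{-1}).$$
We may therefore choose the constant in $\lambda_0$ so that
$$\alpha=-\frac18\iint_{J\times J}\sigma(s)\cdot\sigma(s')\,\frac{1-\cos\vartheta}{(s-s')^2}\,ds\,ds' .$$

At a fixed point off the axis, $\lambda_0$ and $\lambda$ are both bounded uniformly in $Z$. Hence $\lambda-\lambda_0=O(1)$ by Proposition 9. Also $\log|e_3|-\log|P|=-m^+\cdot U+O(1)$.

Let $\rho\to0$ in (10). The density $\sigma$ vanishes near $z$. The angle $\vartheta$ tends to $\pi$ if $z$ separates $s$ from $s'$, and is $O(\rho|s-s'|)$ otherwise. So
$$b(Z,G)=-\iint_{\substack{s,s'\in J\\ s<z<s'}}\frac{\frac12\sigma(s)\cdot\sigma(s')}{(s'-s)^2}\,ds\,ds'+O(1).$$

The integrand vanishes unless both $s$ and $s'$ lie in $\Sigma$. In that case $\sigma(s')=-m^+$, while $\sigma(s)$ is either $-m^+$ or, at a corner, $m^--m^+$. At a corner $m^-\cdot m^+=1$. So the numerator is $1$ or $\frac12$.

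Pairs in the definition of $Q(G)$ with a point outside $J$ satisfy $s'-s\ge\delta_0$. They contribute $O(1)$, and (13) follows. ∎

## 5. Replacing deficits by rings: proof of Theorem 3

In each bounded axis rod $I$ we insert $N$ intervals of equal length $M/N$. They leave gaps $G_0,\dots,G_N$ of lengths $l_0,\dots,l_N>0$, so $M=|I|-\sum l_j$. The numbers $l_j$ and $M$ depend on the rod. Let $Z$ be the union of all inserted intervals, and write $b_j=b(Z,G_j)$. We must make every $b_j$ vanish.

We choose four constants $M_1,N,M_0,\eta$, in this order. Throughout, every rod has $M\le M_1$.

**Choice of $M_1$.** By hypothesis $b(\emptyset,I)>0$ for every $I$. By Lemma 8, for small $M_1>0$ we have
$$b(Z,I)>0\quad\text{whenever } |Z\cap I|=0\text{ and }|Z\cap I'|\le M_1\text{ for all other rods } I'. \tag{14}$$
We also take $M_1$ smaller than $\varepsilon/n$ and smaller than half of every rod length.

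**Choice of $N$.** For all large $N$ the following holds.

> (a) If $M=M_1$ on a rod, then some gap of that rod has $b_j<0$.

Let $s_1<\dots<s_N$ be the lower endpoints of the inserted intervals. The $i$-th and $(i+\nu)$-th intervals contribute at least $(M/N)^2/\big(4(s_{i+\nu}-s_i)^2\big)$ to $Q(G_j)$, for each of the $\nu$ gaps between them.

Since $\sum_i(s_{i+\nu}-s_i)\le\nu|I|$, Jensen's inequality gives
$$\sum_i(s_{i+\nu}-s_i)^{-2}\ge\frac{(N-\nu)^3}{\nu^2|I|^2}.$$
Summing over $\nu\le N/2$, we obtain
$$\max_jQ(G_j)\ge\frac1N\sum_{j=1}^{N-1}Q(G_j)\ge\frac{M^2}{32|I|^2}\log\frac N2 .$$
This holds wherever the intervals are placed. The constant in (13) does not depend on $N$, so (a) follows. Fix such an $N$.

**Choice of $M_0$.** For small $M_0\in(0,M_1)$ the following holds.

> (b) If $M=M_0$ on a rod, then a longest gap of that rod has $b_j>0$.

Suppose not, and take a sequence of counterexamples on a rod $I$ with $M\to0$. Pass to a subsequence along which all interval endpoints converge. The limit set $Z$ satisfies the hypothesis of (14).

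A longest gap has length at least $|I|/(2N+2)$. So along a further subsequence these gaps contain a fixed interval. Lemma 8 then gives $b(Z,I)\le0$, contradicting (14).

**Choice of $\eta$.** For small $\eta>0$ the following holds.

> (c) If $M\ge M_0$ on a rod, then a gap of length $\eta$ has strictly smaller $b$ than a longest gap of that rod.

For a longest gap, $Q$ is bounded by a constant depending only on $N$ and $\mathcal D$. A gap of length $\eta$ is bordered on both sides by intervals of $\Sigma$ of length at least $\delta=\min(1,M_0/N)$. For such a gap,
$$Q\ge\int_0^\delta\!\!\int_0^\delta\frac{ds\,ds'}{(\eta+s+s')^2}=\log\frac{(\eta+\delta)^2}{\eta(\eta+2\delta)},$$
which tends to infinity as $\eta\to0$. So (c) follows from (13). We also take $\eta<|I|/(2N+2)$ for every $I$.

**The fixed point.** Let $\mathcal K$ be the product, over the bounded axis rods, of the polytopes
$$\Big\{l\in\mathbb R^{N+1}:\ l_j\ge\eta,\quad M_0\le|I|-\sum l_j\le M_1\Big\}.$$
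It is nonempty, compact and convex. By Lemma 8, the vector $\mathbf b(l)$ of all the $b_j$ is continuous on $\mathcal K$.

Let $\Pi$ be the nearest-point projection onto $\mathcal K$. By Brouwer's theorem, the map $l\mapsto\Pi(l-\mathbf b(l))$ has a fixed point $l$. At this point,
$$\mathbf b(l)\cdot(l'-l)\ge0\qquad\text{for all }l'\in\mathcal K. \tag{15}$$

Fix a rod. If $l_j>\eta$, we can move a little length from $G_j$ to any other gap of that rod without leaving $\mathcal K$. By (15), $b_j$ is then the smallest of $b_0,\dots,b_N$. This applies to a longest gap, so by (c) no gap has length $\eta$. Hence all the $b_j$ equal a common value $\beta$.

If $\beta>0$, then by (15) no gap can be shortened within $\mathcal K$. This forces $M=M_1$, contradicting (a). If $\beta<0$, no gap can be lengthened. This forces $M=M_0$, contradicting (b).

Thus $\beta=0$ on every rod, and $\mathcal D^Z$ gives a regular solution by Section 3. The twist constants do not jump across the new rings, so their angular momenta vanish. The convergence statement is Lemma 8. ∎

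## 6. Turning struts into deficits: proof of Theorem 4

Subtracting a constant from $\omega$ does not change the metric, and $(z,c)\mapsto(sz,s^{3/2}c)$ is a homothety. So we may assume that $c_0=0$ and that all junctions of $\mathcal D$ lie in $(-1,1)$.

Let $T$ be a large power of $2$. Form $\mathcal D_T$ by inserting the rings $[-2T,-T]$ and $[1,2]$. Keep the twist constants on all bounded axis rods. Give the two unbounded rods the constants
$$c_-=(0,T^3),\qquad c_+=(T^2,0).$$
We will prove that, as $T\to\infty$,
$$b=\tfrac12\log T+O(1)\qquad\text{on every bounded axis rod of }\mathcal D_T. \tag{16}$$

### 6.1 Models between the scales

Put $\tilde e_1=e_1+T^2e_3$ and $\tilde e_2=e_2+T^3e_3$. The three long axis rods have the following flags.

| Rod | Line | Plane |
|---|---|---|
| $(-\infty,-2T)$ | $e_1$ | $\operatorname{span}(e_1,\tilde e_2)$ |
| $(-T,z_1)$ | $e_1$ | $\operatorname{span}(e_1,e_2)$ |
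| $(2,\infty)$ | $e_2$ | $\operatorname{span}(e_2,\tilde e_1)$ |

With $x,y$ centred at $z=0$, consider the Weyl maps
$$\begin{aligned}
\Xi&=[e_1,e_2,\tilde e_1;\ T^{1/2}x/y,\ T^{1/2}y,\ T/x],\\
\Psi_-&=[e_1,e_2,\tilde e_2;\ x,\ Ty/x,\ T^2/y],&
\Psi_+&=[\tilde e_1,e_2,\tilde e_2;\ x,\ Ty/x,\ T^2/y],\\
\Phi_-&=[e_1,\tilde e_2,e_3;\ x,\ y,\ 1/(xy)],&
\Phi_+&=[\tilde e_1,e_2,e_3;\ x,\ y,\ 1/(xy)].
\end{aligned}$$
Each has determinant one. We apply Lemma 5 with these patches:

* $\Xi$ on the single patch $4<r<T/4$, with a cutoff that varies only where $r\asymp1$ or $r\asymp T$;
* $\Psi_+$ on upper half shells filling $T/8<r<2T^2$;
* $\Psi_-$ on lower half shells filling $4T<r<2T^2$;
* $\Phi_\pm$ on half shells filling $r>T^2$;
* in each of the zones $r\lesssim1$ and $r\asymp T$, cylinders carrying the junction models and one patch away from the axis carrying a constant map, as in Proposition 6.

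The patches in the last item have fixed shapes after rescaling the zone to unit size. Their bases are specified below. Wherever one of these models meets an axis rod, it is adapted to that rod's flag, with lengths of orders $(\rho,1,\rho^{-1})$.

### 6.2 Uniform bounds on overlaps

Rescale each of the zones $r\lesssim1$, $r\asymp T$ and $r\asymp T^2$ to unit size, and let $x,y$ now denote the rescaled coordinates. In each zone we use a unimodular basis $(A_1,A_2,A_3)$. The constant patches carry the form for which this basis is orthonormal.

**Zone $r\lesssim 1$.** Take $(A_1,A_2,A_3)=(T^{-1/2}e_1,\,T^{-1/2}e_2,\,Te_3)$. Then
$$\Xi=[A_1,A_2,A_3+T^{-1/2}A_1;\ x/y,\ y,\ 1/x].$$
At the junctions $z_1,\dots,z_n$ and $1$, use $(T^{-1/2}E_1,T^{-1/2}E_2,A_3)$, where $(E_1,E_2,e_3)$ is a standard junction basis. At the junction $2$, use $(A_2,\ A_3+T^{-1/2}A_1,\ A_1)$.

**Zone $r\asymp T$.** Take $(A_1,A_2,A_3)=(T^{-1/2}e_1,\,T^{-1}e_2,\,T^{3/2}e_3)$. Then
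$$\begin{aligned}
\Xi&=[A_1,A_2,A_1+A_3;\ x/y,\ y,\ 1/x],\\
\Psi_-&=[A_1,A_2,A_3+T^{-1/2}A_2;\ x,\ y/x,\ 1/y].
\end{aligned}$$
The map $\Psi_+$ is obtained from $\Psi_-$ by replacing $A_1$ with $A_1+A_3$. At the junction $-T$ use $(A_1,A_2,A_3)$. At the junction $-2T$ use $(A_1,\ A_3+T^{-1/2}A_2,\ A_2)$.

**Zone $r\asymp T^2$.** Take $(A_1,A_2,A_3)=(T^{-1}e_1,\,T^{-1}e_2,\,T^2e_3)$. Then
$$\begin{aligned}
\Psi_-&=[A_1,A_2,A_2+A_3;\ x,\ y/x,\ 1/y],\\
\Phi_-&=[A_1,A_2+A_3,A_3;\ x,\ y,\ 1/(xy)],\\
\Phi_+&=[A_1+T^{-1}A_3,A_2,A_3;\ x,\ y,\ 1/(xy)].
\end{aligned}$$
The map $\Psi_+$ is obtained from $\Psi_-$ by replacing $A_1$ with $A_1+T^{-1}A_3$.

In each zone, all the bases are unimodular and uniformly bounded relative to $(A_1,A_2,A_3)$. All the length functions are independent of $T$. Overlaps meet the axis only over compact parts of single rods. By (F), the distances on overlaps within the zones are bounded independently of $T$.

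Outside the zones, different models overlap only where $|z|<r/2$. We estimate these overlaps in the original coordinates.

The maps $\Psi_\pm$ differ by the shear that sends $e_1$ to $e_1+T^2e_3$ and fixes $e_2$ and $e_3$. For $\Psi_-$, with $|z|<r/2$ and $r\le2T^2$, we have $|e_1|\asymp r^{1/2}$ and
$$|e_3|\le T^{-3}(|\tilde e_2|+|e_2|)\le CT^{-1}r^{-1/2}.$$
Hence $d(\Psi_+,\Psi_-)\le CT/r$. In the same way, $d(\Phi_+,\Phi_-)\le C(T^2/r)^{3/2}$.

Both bounds have uniformly bounded sums over the relevant half shells. By (6), $W$ is bounded independently of $T$, and $W=O(1/r)$ for each fixed $T$. By (F) and uniqueness, the map $\Phi$ given by Lemma 5 is the harmonic map of $\mathcal D_T$. It lies within a distance independent of $T$ from every model above.

### 6.3 The cone angles

Let $\lambda_*$ be the value of $\lambda$ at a fixed point off the axis in the zone $r\lesssim1$. By the gradient estimate, $\lambda-\lambda_*=O(1)$ on fixed compact sets off the axis.

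Apply Proposition 9 on the junction cylinders of this zone. For a junction model itself, (9) shows that $\gamma$ is constant. So $\lambda_0+\log\rho-m\cdot U$ has a finite limit on each adjacent axis rod.

Consider an axis rod adjacent to a junction of this zone. Let $E'$ be the vector of the junction basis that spans the line of its flag, and let $E''$ be the third vector of that basis. We obtain
$$\lim_{\rho\to0}\big(\lambda+\log\rho+\log|E''|-\log|E'|\big)=\lambda_*+O(1). \tag{17}$$

Vectors in the plane $L$ have bounded length as $\rho\to0$, while $|E''|\to\infty$. So if $e_3\equiv sE''$ modulo $L$, then $|e_3|/|E''|\to|s|$.

Every bounded axis rod of $\mathcal D_T$ is adjacent to one of the junctions $z_1,\dots,z_n,1$. On such a rod $P=\pm T^{1/2}E'$ and $e_3=T^{-1}E''$. By (10) and (17),
$$b=\lambda_*-\tfrac32\log T+O(1).$$

On the unbounded rod $(2,\infty)$ we have $E'=A_2$ and $E''=A_1$. Here $P=T^{1/2}E'$, and
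$$e_3=T^{-1}(A_3+T^{-1/2}A_1)-T^{-3/2}A_1\equiv-T^{-3/2}E''\pmod L .$$
This rod has $b=0$ by Section 3.2. Hence
$$0=\lambda_*-2\log T+O(1).$$
Subtracting the two relations gives (16). For large $T$ this proves Theorem 4. ∎

## 7. Proofs of Theorem 1 and Corollary 2

**Theorem 1.** Apply Theorem 4 to $\mathcal D$, and then apply Theorem 3 to the resulting data. Both steps only insert rings. Neither changes the original horizon rods, or the vectors and twist constants next to them. Only the two rings of Theorem 4 carry angular momentum. ∎

**Corollary 2(a).** Start with the rod vector $v=e_1$. For each $L(p,q)$ in the list, complete the current vector $v$ to a basis $(v,w)$ of $\mathbb Z^2$. Then append a horizon rod, followed by an axis rod with vector $qv+pw$.

By the Euclidean algorithm, the last vector can be joined to $e_2$ by a finite sequence of primitive vectors in which consecutive pairs are bases of $\mathbb Z^2$. Append the corresponding axis rods, set all twist constants to zero, and apply Theorem 1.

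**Corollary 2(b).** By Orlik and Raymond [22], $X$ carries a $T^2$ action whose orbit space is a polygon with admissible labels. Removing a fixed point gives rod data without horizons. Inserting a ring removes a tubular neighbourhood $S^1\times B^3$ of a circle orbit. Now apply Theorem 1. ∎
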